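\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\waist}{waist}
\newcommand{\Si}{\Sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\hN}{\widehat{N}}

\title{\textbf{The sharp waist inequality for 3-manifolds of positive scalar curvature via estimates of min-max spheres}}
\author{Claude}
\date{Autonomous unpublished manuscript}

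\begin{document}
\maketitle

\begin{abstract}
We prove that every closed 3-manifold with scalar curvature at least $6$ carries a Morse function whose level sets have connected components of area at most $4\pi$ and diameter at most $3\pi$. The area bound can be lowered unless the manifold is the unit sphere. This establishes, in dimension three, the optimal constant that M. Gromov proposed for his waist conjecture.

The sweepout is grown from immersed min-max spheres. The case of equality follows from a maximum principle for the area on a three-parameter family of spheres.
\end{abstract}

\section{Introduction}

Let $M$ be a closed connected Riemannian 3-manifold, orientable or not, with positive scalar curvature. We determine how small the surfaces in a slicing of $M$ can be made. The normalization $\Scal\geq 6$ is that of the unit sphere $S^3$.

\begin{theorem}\label{main}
If $\Scal\geq 6$, then there is a Morse function $f:M\to\mathbb R$ such that every connected component $F$ of every level set satisfies
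$$\operatorname{Area}(F)\leq 4\pi,\qquad \diam_M(F)\leq 3\pi .$$
Unless $M$ is isometric to the unit sphere, $f$ can be chosen so that the supremum of these areas is less than $4\pi$.
\end{theorem}

Collapsing each component $F$ to a point gives a map from $M$ to a graph. Define
$$\waist_2(M)=\inf_p\ \sup_{q}\ \mathcal H^2(p^{-1}(q)),$$
where $p$ ranges over continuous maps from $M$ to finite graphs. Gromov conjectured that a closed $n$-manifold with $\Scal\geq n(n-1)$ can be sliced, over an $(n-2)$-dimensional complex, into surfaces of area at most a constant $c_n$. He proposed $4\pi$, the value for the round sphere, as the optimal constant (see \cite{G18,G23}). Already for $n=3$ the complex must be allowed to branch: Montezuma \cite{Mo} found metrics on $S^3$ with $\Scal\geq6$ for which every sweepout over an interval has an arbitrarily large slice. We prove the sharp form of the conjecture for $n=3$ and identify the extremal manifold.

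\begin{theorem}\label{waist}
If $\Scal\geq6$, then $\waist_2(M)\leq 4\pi$, with equality if and only if $M$ is isometric to the unit sphere.
\end{theorem}

Although $\Scal\geq6$ does not bound the volume, Theorem \ref{main} shows that a rational homology sphere can be cut into comparable parts by one small surface.

\begin{corollary}\label{cut}
Suppose that $\Scal\geq 6$ and $b_1(M)=0$, and let $c<1/3$. Then a connected embedded surface of area at most $4\pi$ divides $M$ into two parts of volume at least $c\Vol(M)$.
\end{corollary}

We recall the closest earlier results. Gromov and Lawson \cite{GL} obtained slicings with bounded diameters. Marques and Neves \cite{MN} proved that a 3-sphere with $\Scal\geq6$ and $\Ric>0$ has width at most $4\pi$, and used Ricci flow to show that only the round metric gives equality. Song \cite{So18} proved, with no assumption on the Ricci curvature, that $M$ contains an embedded minimal surface of area at most $4\pi$, again with rigidity. That theorem provides one surface and not a slicing. Liokumovich and Maximo \cite{LM} proved Gromov's conjecture for $n=3$ with non-sharp constants. In our normalization their slices have area at most $56\pi/3$, diameter at most $26\pi/3$ and genus at most $13$. Liokumovich and Wang \cite{LW} obtained area and diameter bounds for non-compact manifolds. For $n\geq4$ a bound on the diameters of the fibers is the subject of the recent preprint \cite{OAI}.

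For special topologies, such as $S^3$, the area inequality by itself is within reach of the methods of \cite{KLS,LM}. In general those methods produce index one surfaces that may have odd genus, and for these the conformal balancing argument gives only $16\pi/3$. Moreover, the diameters in \cite{LM} are controlled by further cuts, which cost area. To our knowledge Theorem \ref{main} is the first result to give the constant $4\pi$ for all closed $M$, to combine it with a diameter bound, or to treat equality for the waist. Unlike \cite{LM}, we do not bound the genus.

The main idea comes from Liokumovich and Zhou \cite{LZ}. When $\Ric>0$, they estimate a single min-max surface using its Morse index, and then grow the whole sweepout from that surface without increasing area. We apply this scheme in each piece obtained by cutting $M$ along stable minimal surfaces, as in \cite{LM}. Three further steps are needed.
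\begin{itemize}
\item The starting surface is an \emph{immersed} sphere of index one, projected from a finite cover of the piece. Following Song \cite{So18}, we color its complement with two colors.
\item We grow the sweepout by steps of small volume, each of which decreases the sum of the area and a non-negative volume term. The process stops at one of Gromov's $\mu$-bubbles \cite{G23} within a bounded distance, and we restart it from each component. The diameter bound then costs no area.
\item If the starting sphere has area exactly $4\pi$, we show that the areas of nearby, almost minimal spheres satisfy an elliptic inequality. Either the sweepout can be diverted through a smaller sphere, or there is a three-parameter family of totally geodesic spheres.
\end{itemize}

Section \ref{spheres} produces the spheres and estimates them. Section \ref{chains} converts discrete families of sets into Morse functions, and Section \ref{pieces} sweeps out a piece. The results stated above are proved in Section \ref{proofs}. Section \ref{discussion} lists some remaining questions.

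\section{Area and diameter estimates for min-max spheres}\label{spheres}

We write $|S|$ for the area of a surface, counted with multiplicity. If $S$ has a unit normal $\nu$, second fundamental form $A$, mean curvature $H=\Div_S\nu$ and Gauss curvature $K$, we set
$$Q_S(\psi)=\int_S|\nabla\psi|^2-\big(|A|^2+\Ric(\nu,\nu)\big)\psi^2 .$$
The Gauss equation reads
\begin{equation}\label{gauss}
|A|^2+\Ric(\nu,\nu)=\tfrac12\big(\Scal+|A|^2+H^2\big)-K .
\end{equation}
An immersed sphere is always two-sided, and its index is the index of $Q$ on functions on $S^2$.

We use the estimate of Schoen and Yau \cite{SY} in the following form. The proof in \cite[\S2]{LZ} uses only the stated hypothesis. Put $r_\L:=\pi\sqrt{3/(2\L)}$ for $\L>0$.

\begin{lemma}\label{SY}
Let $S$ be a compact connected surface such that $\int|\nabla\psi|^2+K\psi^2\geq\L\int\psi^2$ for all $\psi$ vanishing on $\partial S$. If $\partial S\neq\emptyset$, every point is within distance $r_\L$ of $\partial S$. If $S$ is closed, then $\diam S\leq r_\L$, $\chi(S)>0$ and $|S|\leq4\pi/\L$.
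\end{lemma}

The assertions for closed $S$ follow by removing a small disc and by taking $\psi=1$.

\begin{lemma}\label{index}
Let $\Si$ be an immersed minimal sphere of index at most one. Suppose that $\Scal\geq2\L$ within distance $5r_\L$ of some point of $\Si$. Then the intrinsic diameter of $\Si$ is at most $2r_\L$, and
\begin{equation}\label{hersch}
\int_\Si\big(\Scal+|A|^2\big)\leq24\pi .
\end{equation}
In particular, if $\Scal\geq6$, then $|\Si|\leq4\pi$ and $\diam\Si\leq\sqrt2\,\pi$.
\end{lemma}

\begin{proof}
We argue as in \cite{LZ,MN}. Of two disjoint domains in $\Si$, one is stable. By \eqref{gauss} and Lemma \ref{SY}, there are no two disjoint intrinsic balls of radius greater than $r_\L$ on which $\Scal\geq2\L$. So no point is at intrinsic distance $3r_\L$ from the given one. Hence $\Scal\geq2\L$ on all of $\Si$, and the diameter bound follows.

Let $\varphi>0$ be the first eigenfunction of $Q_\Si$. By Hersch's argument \cite{He} there is a conformal diffeomorphism $(y_1,y_2,y_3):\Si\to S^2\subset\mathbb R^3$ with $\int y_i\varphi=0$. Then
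$$0\leq\sum_iQ_\Si(y_i)=8\pi-\tfrac12\int_\Si(\Scal+|A|^2)+4\pi .\qedhere$$
\end{proof}

Every Riemannian 3-sphere contains an embedded minimal sphere of index at most one. Indeed, if none is stable, the Simon--Smith construction gives one of index one \cite[\S3]{MN}. We need a version with boundary. Results of this kind are due to Ketover, Liokumovich and Song \cite{KLS}. We give a direct reduction to the closed case, using cylindrical ends as in \cite{So23}.

\begin{proposition}\label{interior}
Let $Y$ be diffeomorphic to $S^3$ with finitely many disjoint balls removed. Let $g$ be a metric on $Y$ with $\Scal\geq6$ and strictly stable minimal boundary. Then $\Int Y$ contains an embedded minimal sphere of index at most one.
\end{proposition}

\begin{proof}
We may assume $\partial Y\neq\emptyset$.

\textbf{Step 1.} Let $u>0$ be a first Jacobi eigenfunction on each component of $\partial Y$, with eigenvalue $\lambda>0$. The inward normal graphs of $tu$, $0\leq t\leq t_0$, foliate a collar. Along their orthogonal trajectories $g=u_t^2dt^2+\gamma_t$, where $u_0=u$. For small $t_0$, the mean curvature of the leaves in the direction $\partial_t$ satisfies $0<H_t\leq Ct$ when $t>0$.

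Fix a large $L$. For large $j$ choose a smooth $\theta=\theta_j:[-L,t_0]\to(0,t_0]$ with
$$\theta(t)=t\ \text{ for } t\geq1/j,\qquad 0<\theta'\leq1,\qquad\theta\theta''\leq1/j .$$
For instance, solve $\theta'=p(\theta)$, where $p=1$ on $[1/j,\infty)$, $p(\theta)=\theta$ near $0$, and $p^2$ varies slowly as a function of $\log\theta$. Note that $\theta_j\to\max(t,0)$ uniformly.

Replace the collar by $\partial Y\times[-L,t_0]$ with the metric $g_j=u_\theta^2dt^2+\gamma_\theta$. Its leaves have mean curvature $\theta'H_\theta>0$. The formula $\Scal=2K-2\Delta u/u-2\partial_tH/u-H^2-|A|^2$ gives
$$\Scal_{g_j}=\theta'^2\Scal_g+(1-\theta'^2)\Big(2K-\frac{2\Delta u}{u}\Big)-\frac{2\theta''H}{u},$$
with the geometric quantities on the right evaluated on the leaf $\theta$. On $\partial Y$ we have $2K-2\Delta u/u=\Scal+|A|^2+2\lambda>6$. Thus $\Scal_{g_j}\geq5$ for large $j$.

Close each end with a ball foliated by strictly mean convex spheres, and extend $t$ accordingly. To do so, join the last leaf metric to a round one, shrink it fast enough along the way, and finish with a Euclidean ball. No curvature bound is imposed on these caps. The result is a 3-sphere, so it contains an embedded minimal sphere $\Si_j$ of index at most one.

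By the maximum principle $\Si_j$ is not contained in $\{t<t_0\}$. If $L$ is large, Lemma \ref{index} shows that $\Si_j$ stays away from the caps and that $|\Si_j|\leq24\pi/5$. It remains to prove that $\Si_j$ avoids $\{t\leq1/j\}$ for some $j$.

\textbf{Step 2.} Outside the caps the metrics $g_j$ are uniformly positive and bounded in $C^1$. So the $\Si_j$ have bounded mean curvature in a fixed smooth metric. A subsequence converges to an integral varifold $V$ of bounded mean curvature. By the monotonicity formula $\Si_j\to\spt V$ in the Hausdorff sense. Thus $\spt V$ is connected and is not contained in $\{t<t_0\}$.

Let $\alpha$ be the angle between a tangent plane and the leaf through its base point. Then
$$\Div_{\Si_j}\big(\zeta(t)\partial_t\big)=\zeta'\sin^2\alpha+\zeta\,\big(\theta'u_\theta H_\theta+O(\sin^2\alpha)\big),$$
uniformly in $j$. Take $\zeta=-e^{-C_1t}(s-t)_+$, with $C_1$ large and $0\leq s<t_0$. Integration gives
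$$\int_{\Si_j\cap\{t<s\}}\sin^2\alpha\leq C\int_{\Si_j}(s-t)_+\theta_j .$$
In the limit,
\begin{equation}\label{tilt}
\int_{\{t<s\}}\sin^2\alpha\,dV\leq Cs^2m(s),\qquad m(s):=\|V\|(\{0<t<s\}).
\end{equation}

For $s=0$ this says that $V$ is tangent to the leaves in $\{t<0\}$. Its restriction to any slab in that region therefore has bounded mean curvature, and so has mass either zero or at least a fixed positive constant. Hence $\spt V\cap\{t<0\}$ lies in finitely many leaves.

Let $V'$ be the restriction of $V$ to $\Int Y$, where it is stationary for $g$. Cutting off a vector field between $t=0$ and $t=s$ produces an error in the first variation of at most
$$Cm(s)+\frac Cs\int_{\{0<t<s\}}\sin\alpha\,dV\leq Cm(s),$$
by \eqref{tilt}. Since $m(s)\to0$, the varifold $V'$ is stationary in a smooth extension of $Y$.

We now use the strong maximum principle \cite{SW}, \cite[Theorem 4]{W10}. If a stationary integral varifold lies on one side of a connected minimal surface and touches it, then it is the sum of a non-zero varifold supported on that surface and one supported away from it. As $V'$ has no mass on $\partial Y$, its support avoids $\partial Y$. By connectedness $\spt V=\spt V'\subset\Int Y$, which finishes the proof.
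\end{proof}

A metric is \emph{bumpy} if no closed immersed minimal surface has a non-zero Jacobi field. Such metrics are $C^\infty$-dense \cite{W17}. A \emph{wall} is an embedded minimal sphere or projective plane whose universal cover is stable.

Suppose that $\Scal\geq6$. By Lemma \ref{SY}, every closed connected two-sided stable embedded minimal surface is a wall. Also, stable immersed spheres have area at most $4\pi/3$ and diameter less than $\pi$. By Schoen's curvature estimate \cite{Sc} they form a smoothly compact set, even as the metric varies in a convergent sequence. For a bumpy metric they are strictly stable and finite in number.

\begin{proposition}\label{decomp}
Let $M$ be bumpy with $\Scal\geq6$. There is a finite family of disjoint walls such that the metric completion $N$ of each component of their complement has the following properties.
\begin{itemize}
\item[(a)] $\partial N$ is a strictly stable minimal surface, possibly empty, and $\Int N$ contains no wall.
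\item[(b)] $\pi_1(N)$ is finite.
\item[(c)] $\Int N$ contains an immersed minimal sphere of index one. It is either \emph{simple}, meaning that almost every point of its image has one preimage, or \emph{double}, meaning that it factors through a covering $S^2\to\mathbb RP^2$.
\end{itemize}
\end{proposition}

We call these manifolds $N$ the \emph{pieces} of $M$.

\begin{proof}
By Meeks and Yau \cite{MY}, $\pi_2(M)$ is generated as a $\pi_1$-module by finitely many area-minimizing spheres with disjoint images, each an embedding or a double cover of an embedded projective plane. Extend their images to a maximal family of disjoint walls. This gives (a).

The walls lift to embedded spheres in the universal cover $\widetilde M$. The closure $\widetilde N$ of a complementary region over $N$ is simply connected. Let $Z$ be $\widetilde N$ with a ball attached to each boundary sphere. The inclusion $\widetilde N\to Z$ is onto on $H_2$. It extends to a map $\widetilde M\to Z$ that sends each lifted wall into one of the balls. The lifted walls generate $H_2(\widetilde M)$, so $H_2(Z)=0$.

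Suppose that $Z$ is non-compact. Then it is contractible. A non-trivial orientation-preserving deck transformation of $\widetilde N$ preserves no boundary sphere, since it would have a fixed point there. The group of orientation-preserving deck transformations therefore acts freely on $Z$. The quotient is a closed aspherical connected summand of the orientation cover of $M$, which positive scalar curvature excludes \cite{GL}. So $Z$ is compact, and (b) holds. By the Poincar\'e conjecture \cite{MT}, $Z$ is a 3-sphere.

Cut $\widetilde N$ along a maximal disjoint family of stable embedded spheres, and apply Proposition \ref{interior} to one part. We obtain an embedded sphere $\widetilde\Si\subset\Int\widetilde N$ of index exactly one. By unique continuation its distinct translates meet in sets of zero area. Its stabilizer acts freely on $S^2$, and so has order one or two. The projection of $\widetilde\Si$ satisfies (c).
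\end{proof}

\section{Chains of sets and Morse functions}\label{chains}

We use sets of finite perimeter \cite{Ma}, and write $P$ for the perimeter. A \emph{$\delta$-chain of height $a$} from $E$ to $F$ is a finite sequence
$$E=E_0\subset E_1\subset\dots\subset E_m=F,\qquad P(E_k)\leq a,\qquad \Vol(E_{k+1}\setminus E_k)\leq\delta .$$
A \emph{block of area $a$} is a compact 3-manifold with a Morse function that is locally constant on the boundary, has no critical points there, and has all level sets of area at most $a$.

The next lemma is related to the construction of nested sweepouts by Chambers and Liokumovich \cite{CL}. Its second step is a Fourier argument in the manner of Falconer \cite{Fa}.

\begin{lemma}\label{morse}
Given $(M,g)$ and $\eps>0$, there is $\delta=\delta(\eps)>0$ such that the following holds for all metrics $g/2\leq g'\leq2g$. Let $U\to(M,g')$ be a local isometry. Let $E,F\subset U$ be smooth closed domains with $E\subset\Int F$. Suppose that $Y=F\setminus\Int E$ is compact and that $\Int Y$ maps injectively to $M$. If there is a $\delta$-chain of height $a$ from $E$ to $F$, then $Y$ is a block of area $a+\eps$, with a function $f$ such that $f=0$ on $\partial E$, $f=1$ on $\partial F$ and $0<f<1$ inside.
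\end{lemma}

\begin{proof}
It suffices to obtain the bound $a+6\eps$.

\textbf{Step 1.} We reduce to a single smooth layer. Move the chain by a diffeomorphism, $C^1$-close to the identity, that takes $Y$ into its interior. Let $v$ be the sum of the characteristic functions of the moved sets. Choose smooth functions $v_i$, equal to $v$ outside a compact subset of $\Int Y$, with $v_i\to v$ in $L^1$ and $\int|\nabla v_i|\to\int|Dv|$.

By the coarea formula and lower semicontinuity, along a subsequence $\{v_i\geq s\}\to\{v\geq s\}$ in $L^1$ and in perimeter for almost every $s$. Choose one such $s$, regular for all $v_i$, between each two consecutive integers, and put $E$ and $F$ back at the ends. This gives a $2\delta$-chain of height $a+\eps$ made of smooth domains, each in the interior of the next.

Between two neighbors insert a domain whose perimeter is within $\eps$ of the infimum over all sets between them. By the same approximation it can be taken smooth and strictly between them. Functions on consecutive layers can be concatenated and smoothed along the common boundary, near which their level sets are graphs of small slope. Passing to complements for half of the layers, we may therefore assume that
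$$\Vol(Y)\leq2\delta,\qquad P(E)\leq a+\eps,\qquad P(F)\leq P(G)+\eps\quad\text{for } E\subset G\subset F .$$

\textbf{Step 2.} We find a function on $Y$ with small level sets. Fix an embedding $M\subset\mathbb R^D$ that is $1$-Lipschitz for $g/2$, and let $\mu$ be the image of the volume measure of $Y$. The Fourier expression for the Riesz energy gives
$$c\int_{S^{D-1}}\int_0^\infty|\widehat\mu(re)|^2r^{3/2}\,dr\,de=\iint|x-y|^{-5/2}\,d\mu\,d\mu\leq C\delta .$$
Also $|\widehat\mu|\leq2\delta$. By the Cauchy--Schwarz inequality, $\int_{\mathbb R}|\widehat\mu(re)|\,dr\leq C\sqrt\delta$ for a set of $e$ of positive measure. Choose such an $e$ so that $\phi=\langle\cdot,e\rangle$ and $\phi_0=\phi|_{\partial Y}$ are Morse functions and $d\phi\neq0$ along $\partial Y$.

The measure $\phi_*\mu$ has density at most $C\sqrt\delta$. By the coarea formula and continuity, $|Y\cap\{\phi=s\}|\leq\eps$ for all $s$, provided $\delta$ is small. Compare $F$ with $E\cup(Y\cap\{\phi>s\})$. This gives $|\partial F\cap\{\phi<s\}|\leq|\partial E\cap\{\phi<s\}|+2\eps$, and hence
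\begin{equation}\label{halves}
|\partial E\cap\{\phi>s\}|+|\partial F\cap\{\phi<s\}|\leq a+3\eps .
\end{equation}

\textbf{Step 3.} We correct the boundary values. Rescale $\phi$ to take values in $(1/3,2/3)$. Let $(y,t)$ be normal coordinates along $\partial Y$. After a $C^1$-small change near $\partial Y$, we may assume that $\phi=\phi_0(y)+b(y)t$ for small $t$, with level sets of area at most $2\eps$.

Let $\beta(\tau)=e^{-3\tau/(1-\tau)}$ on $[0,1)$ and $\beta=0$ on $[1,\infty)$, so that $\beta''\geq|\beta'|$. For small $\sigma$ put
$$f=\phi-\phi_0\,\beta(t/\sigma)\ \text{ near }\partial E,\qquad f=\phi+(1-\phi_0)\,\beta(t/\sigma)\ \text{ near }\partial F,$$
and $f=\phi$ elsewhere. We examine the collar $0<t<\sigma$ of $\partial E$; the other collar is symmetric.

Here $f=(1-\beta)(\phi_0+\kappa b)$ with $0<\kappa=t/(1-\beta)\leq\sigma$. Since $\phi_0$ is Morse, the level curves of the functions $f(\cdot,t)$ have uniformly bounded length. So the area of $\{f=s\}$ in the collar exceeds the area of its projection to $\partial E$, counted with multiplicity, by at most $C\sigma$.

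This projection lies in $\{\phi_0\geq s-C\sigma\}$. As $f$ is strictly concave in $t$, the multiplicity is at most two, and it equals two only where $|\phi_0-s|\leq C\sigma$. The area in the collar is thus at most $|\partial E\cap\{\phi>s\}|+o(1)$ as $\sigma\to0$, uniformly in $s$. By \eqref{halves}, all level sets of $f$ have area at most $a+5\eps+o(1)$.

Finally, at a critical point in the collar, $y$ is near a critical point of $\phi_0$, so $|b|\geq b_0>0$. Also $\phi_0|\beta'|/\sigma=|b|$. Therefore $|\partial_t^2f|\geq b_0/\sigma$, the mixed derivatives are bounded, and the Hessian in $y$ is close to that of $\phi_0$. So $f$ is Morse for small $\sigma$. Clearly $\partial_tf\neq0$ on $\partial Y$.
\end{proof}

\section{Sweepouts of the pieces}\label{pieces}

In this section $M$ is bumpy, $\Scal\geq6$, and $N$ is a piece. Extend $N$ by thin open collars $\partial N\times[0,2t_1)$ to a manifold $\hN$ with a local isometry to $M$. By strict stability we can arrange that the leaves $t>0$ have positive mean curvature in the direction pointing away from $N$. Let $N'$ be $N$ together with the parts $t\leq t_1$ of the collars. Perimeters and distances are measured in $\hN$.

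For a smooth function $w$ without critical points on a ball, put $H_w=\Div(\nabla w/|\nabla w|)$. If $V=\{w<s\}\setminus G$ is relatively compact in that ball, the divergence theorem gives
\begin{equation}\label{calib}
P(G\cup V)\leq P(G)+\int_VH_w .
\end{equation}

\begin{definition}
A closed set $E\subset\hN$ of finite perimeter is \emph{concave} if $\partial E$ is a compact subset of $\Int N$, and near each $p\in\partial E$ there is a smooth function $w$ with
$$w(p)=0,\qquad dw\neq0,\qquad H_w<0,\qquad\{w\leq0\}\subset E .$$
A \emph{front} is a connected two-sided closed embedded surface in $\Int N$ of area at most $16\pi/9$ and diameter at most $\pi$.
\end{definition}

\begin{lemma}\label{descent}
Let $E$ be concave and non-empty, and let $\delta>0$. There is a $\delta$-chain of height $P(E)$ from $E$ to a smooth closed domain $G$ such that:
\begin{itemize}
\item[(a)] $E\subset\Int G$, and every component of $G$ meets $E$;
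\item[(b)] $G\setminus E$ lies in $N$, within distance $3\pi/4$ of $\partial E$;
\item[(c)] each component of $\partial G$ is a component of $\partial N$ or a front. On each such front $H\leq0$ for the outward normal of $G$, and $H<0$ at some point whose distance from $E$ exceeds $0.04$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a smooth $\rho$ with $|\rho-\dist(\cdot,E)|<0.01$ and $|\nabla\rho|\leq1.01$, and a regular value $\ell\in(2.2,2.3)$. Since $1.01\cdot2\pi/3<2.15$, there is a smooth non-decreasing function $\eta$ on $(-\infty,\ell)$ that vanishes up to $0.05$, tends to $\infty$ at $\ell$, and satisfies $1.01\,\eta'\leq\frac34(1+\eta^2)$. Then $h=\eta(\rho)$ satisfies
\begin{equation}\label{h}
h\geq0,\qquad3+\tfrac34h^2-|\nabla h|\geq\tfrac94 .
\end{equation}
Choose $\ell'<\ell$ so close to $\ell$ that $d\rho\neq0$ and $h>|H_\rho|$ on $N'\cap\{\rho=\ell'\}$. Call a set $F$ admissible if $E\subset F\subset E\cup(N'\cap\{\rho\leq\ell'\})$, and put
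$$\cA(F)=P(F)+\int_{F\setminus E}h .$$
Like the perimeter, this functional satisfies
\begin{equation}\label{sub}
\cA(F\cup F')+\cA(F\cap F')\leq\cA(F)+\cA(F') .
\end{equation}

Let $E_0=E$. Let $E_{k+1}$ minimize $\cA$ among admissible $F\supset E_k$ with $\Vol(F\setminus E_k)\leq\delta$. Stop at the first $m$ with $\Vol(E_m\setminus E_{m-1})<\delta$, and put $G=E_m$. Since $P(E_k)\leq\cA(E_k)\leq P(E)$, this is a $\delta$-chain of the required height.

We claim that
\begin{equation}\label{inner}
\cA(E_k)\leq\cA(F)\qquad\text{whenever }E\subset F\subset E_k .
\end{equation}
Indeed, by induction $\cA(F\cap E_{k-1})\geq\cA(E_{k-1})$, so \eqref{sub} gives $\cA(F)\geq\cA(F\cup E_{k-1})\geq\cA(E_k)$.

If $F$ is admissible and $\Vol(F\setminus G)$ is small, then $\cA(F\cup G)\geq\cA(G)$, because the last volume constraint was not attained. With \eqref{sub} and \eqref{inner} this gives $\cA(F)\geq\cA(G)$. So $G$ is a local minimizer among admissible sets.

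Next we show that $\partial G$ touches neither obstacle. Let $p\in\partial E$, with $w$ as in the definition. Replace $w$ by $w+c\dist(\cdot,p)^2$, with $c>0$ so small that still $H_w<0$. For small $s>0$ the set $V=\{w<s\}\setminus G$ lies in a small neighborhood of $p$, where $h=0$. By \eqref{calib} and minimality, $V$ has measure zero. So $G$ contains a neighborhood of $p$.

At a point of the outer obstacle, apply the same argument to the complement of $G$, starting from $w=\ell'-\rho$ or $w=t_1-t$. In both cases $H_w<h$, so removing $G\cap\{w<s\}$ would lower $\cA$ unless this set has measure zero.

By the regularity theory for perimeter minimizers in dimension three, $\partial G$ is a smooth closed surface with $H=-h$. The second variation gives $Q_{\partial G}(\psi)+\int(\partial_\nu h)\psi^2\geq0$. By \eqref{gauss}, \eqref{h} and $|A|^2\geq H^2/2$, every component satisfies the hypothesis of Lemma \ref{SY} with $\L=9/4$. So it has area at most $16\pi/9$ and diameter less than $\pi$.

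Suppose that $G$ meets a collar $\{t\geq0\}$ which is not contained in $E$. At a point of $G$ where $t$ is largest we have $0\geq-h=H\geq H_t\geq0$. So $t=0$ there, and by the strong maximum principle that component of $\partial G$ is a component of $\partial N$. Together with $\ell+0.01<3\pi/4$, this proves (b).

All other components of $\partial G$ lie in $\Int N$. The function $h$ cannot vanish identically on one of them, since that component would be a wall. This proves (c). Finally, deleting a component of $G$ that misses $E$ would contradict \eqref{inner}.
\end{proof}

\begin{definition}
A \emph{$\delta$-seed of height $a$} consists of concave sets $E^+,E^-$ whose interiors cover $\hN$, together with a $\delta$-chain of height $a$ from $\hN\setminus E^-$ to $E^+$. We require $X=E^+\cap E^-$ to be a non-empty compact connected subset of $\Int N$ of diameter less than $1.45\pi$.

A piece is \emph{$a$-divisible} if finitely many disjoint fronts cut it into blocks of area $a$ whose images in $M$ have diameter at most $2.95\pi$.
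\end{definition}

\begin{proposition}\label{grow}
If $N$ has a $\delta(\eps)$-seed of height $a$, then $N$ is $(a+\eps)$-divisible.
\end{proposition}

\begin{proof}
Lemma \ref{descent} enlarges $E^\pm$ to $G^\pm$. Take the complements of the chain for $E^-$ in reverse order, then the chain of the seed, then the chain for $E^+$. This is a $\delta$-chain of height $a$ from $\hN\setminus\Int G^-$ to $G^+$. By Lemma \ref{morse},
$$Y_0=G^+\cap G^-=X\cup(G^+\setminus E^+)\cup(G^-\setminus E^-)$$
is a block of area $a+\eps$. It is connected, lies in $N$, and has diameter at most $1.45\pi+3\pi/2$.

Since $\pi_1(N)$ is finite, every front separates $\hN$. For a front $S\subset\partial Y_0$, let $D_S$ be the component of $\hN\setminus S$ disjoint from $Y_0$. These sets are disjoint and cover $N\setminus Y_0$.

On $S$ we have $H\leq0$ and $H\not\equiv0$. Mean curvature flow for a short time moves $S$ into $D_S$, decreases its area and makes $H<0$. So one step of small volume enlarges $\hN\setminus D_S$ to a concave set of perimeter at most $|S|\leq a$. Lemma \ref{descent} enlarges this set to a domain $G$. By Lemma \ref{morse}, $G\cap\overline{D_S}$ is a block of area $a+\eps$. It is connected and has diameter less than $2.95\pi$. Repeat the construction at each front in $\partial G$, and so on.

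Let $S_1,S_2,\dots$ be fronts, each produced from the preceding one. Then $S_{k+1}$ contains a point at distance more than $0.04$ from $\hN\setminus D_{S_k}$, a set which contains $S_1,\dots,S_k$. As $N$ is compact, such sequences have bounded length. So the process ends after finitely many steps, and the blocks then fill $N$.
\end{proof}

\begin{lemma}\label{glue}
Suppose that all pieces of $M$ are $a$-divisible, and let $\eps>0$. Then $M$ has a Morse function whose level sets have components of area at most $\max(a,32\pi/9)+\eps$ and diameter at most $2.95\pi+\eps$.
\end{lemma}

\begin{proof}
Shrink the blocks by diffeomorphisms $C^1$-close to the identity, leaving a thin tubular neighborhood of each wall and front.

Let $T$ be a thin slab parallel to a two-sided wall or front, or a thin tubular neighborhood of a one-sided wall. Then $P(T)\leq32\pi/9+\eps/2$. Apply Lemma \ref{morse} to the chain $\emptyset\subset T$. We get a Morse function on $T$ with level sets of area at most $32\pi/9+\eps$, which attains its maximum along all of $\partial T$. We call this function, composed with any non-constant affine map of $\mathbb R$, a fold.

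Use a fold on the neighborhood of each one-sided wall. On a product neighborhood, any prescribed values and signs of the normal derivative at the two ends can be matched by monotone functions of the normal coordinate and at most two folds. Smooth the resulting function along the interfaces, as in Lemma \ref{morse}. Every interface component is a regular component of a level set. So every other component of a level set lies in a single block, fold or monotone slab.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{waist} and Corollary \ref{cut}}\label{proofs}

\subsection*{Seeds from spheres}

Let $g$ be a metric with $\Scal\geq6$, and let $\Si$ be a simple or double minimal sphere of index one for $g$. Suppose that $\Si\subset\Int N$, where $N$ is a piece for some bumpy metric, possibly different from $g$. Seeds in the next three lemmas are taken with respect to $g$.

We first divide $\hN\setminus\Si$ into open sets $B$ and $W$. If $\Si$ is double, put $B=\hN\setminus\Si$ and $W=\emptyset$.

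If $\Si$ is simple, note that every loop has even intersection number with $\Si$. Indeed, its full preimage in the universal cover is a finite union of closed curves, each of which has even intersection number with a lift of $\Si$. So parity defines $B$ and $W$, and the color changes across $\Si$ at every point with one preimage. Up to interchange, the coloring on a connected neighborhood of $\Si$ does not depend on $N$.

Let $\varphi>0$ be the first eigenfunction of $Q_\Si$, with eigenvalue $\lambda_1<0$. Put
$$\Phi(x,s)=\exp_x\big(s\varphi(x)\nu(x)\big),\qquad X_\tau=\Phi\big(S^2\times[-\tau,\tau]\big).$$
For small $\tau$ the map $\Phi$ is a local diffeomorphism, and the surfaces $s=\pm\tau$ have outward mean curvature $\lambda_1\tau\varphi+O(\tau^2)<0$. So the sets $B\cup X_\tau$ and $W\cup X_\tau$ are concave. Their intersection is $X_\tau$, which has diameter less than $1.45\pi$ by Lemma \ref{index}.

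\begin{lemma}\label{seed}
As $\tau\to0$, both $P(B\setminus X_\tau)$ and $P(W\setminus X_\tau)$ are at most $|\Si|+o(1)$. Hence for all $\delta,\eps>0$ there is a $\delta$-seed of height $|\Si|+\eps$.
\end{lemma}

\begin{proof}
The boundary of $B\setminus X_\tau$ consists of points $\Phi(x,\pm\tau)$ that lie in $B$. Suppose that $\Si$ is simple. For almost every $x$, exactly one of these two points lies in $B$ once $\tau$ is small, and the other lies in $W$. The bound follows by dominated convergence. If $\Si$ is double, then $\varphi$ is invariant under the covering involution. So $S^2\times\{\pm\tau\}$ covers its image at least twice, and the bound follows again.

For the seed take $E^+=B\cup X_\tau$ and $E^-=W\cup X_\tau$. The chain has a single step, of volume $\Vol(X_\tau)$.
\end{proof}

With Proposition \ref{grow} and Lemma \ref{glue}, this already gives the area bound $4\pi+\eps$ for bumpy metrics. To remove $\eps$ and treat equality we study the spheres of largest area.

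\subsection*{Spheres of area $4\pi$}

An immersed minimal sphere is \emph{extremal} if it has index at most one and area $4\pi$. It is then unstable. By \eqref{hersch} it is totally geodesic, and $\Scal=6$ along it. Two of its sheets through a point either coincide or are transverse, so it is simple or double.

We call an extremal sphere $\Si\subset\Int N$ \emph{avoidable} if every neighborhood $\mathcal U$ of $\Si$ admits $\gamma>0$ with the following property: for each $\delta>0$ there is a $\delta$-seed of height $4\pi-\gamma$, all of whose sets agree with $B$ or $W$ outside $\mathcal U$. We also require $E^\pm$ to remain concave for metrics $C^1$-close to $g$. This will be automatic, since our barriers are finitely many compact pieces of surfaces with $H<0$.

\begin{lemma}\label{nonemb}
An extremal sphere that is not an embedding is avoidable.
\end{lemma}

\begin{proof}
\emph{Case 1: $\Si$ is double.} We use the idea of the catenoid estimate of Ketover, Marques and Neves \cite{KMN}. Points of a surface have zero capacity. So there is a smooth $0\leq\psi_0\leq1$, invariant under the involution and vanishing on a non-empty open set $D$, with $1-\psi_0$ as small as we like in $H^1$. We may thus assume that $Q_\Si(\psi\varphi)\leq-c<0$ for all $\psi$ on the segment from $\psi_0$ to $1$. Fix $\tau$ so small that the normal graphs of $s\psi\varphi$ have area at most $4\pi-cs^2/4$ for all these $\psi$ and all $|s|\leq\tau$.

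Consider the sets $\Phi(\{(x,s):|s|<\sigma\psi(x)\})$. As in Lemma \ref{seed}, their perimeter is at most the average area of the two graphs of $\pm\sigma\psi\varphi$ over the support of $\psi$. First let $\sigma$ grow from $0$ to $\tau$ with $\psi=\psi_0$; the perimeter is at most $4\pi-|D|$. Then let $\psi$ move from $\psi_0$ to $1$; the perimeter is at most $4\pi-c\tau^2/4$. The sets increase from $\emptyset$ to $X_\tau$, continuously in volume. Their complements give the required chains for $E^+=\hN$ and $E^-=X_\tau$.

\emph{Case 2: $\Si$ is simple.} Two sheets cross along a curve. In normal coordinates at a point $p$ of this curve they are planes, and they divide a small ball into four closed wedges. After a rotation, a given wedge is $\{x_1\geq b|x_2|\}$ with $b>0$. The function
$$w=x_1+x_3^2-2x_2^2$$
satisfies $H_w\leq-1$ near $p$, and on the wedge it increases along rays from $p$. Let $V(p,\sigma)$ be the union of the sets $\{w\leq\sigma\}$ in the four wedges. It is a connected neighborhood of $p$ that shrinks to $p$ as $\sigma\to0$.

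Write $V=V(p,\sigma)$. The set $B\setminus X_\tau$ avoids both sheets, so we can apply \eqref{calib} to the complement of its part in each wedge. This gives
\begin{equation}\label{gain}
P\big(B\setminus(X_\tau\cup V)\big)\leq4\pi-\Vol(B\cap V)+o(1)\qquad(\tau\to0).
\end{equation}
By lower semicontinuity $P(B\setminus V)\leq4\pi-\Vol(B\cap V)$. The same estimates hold for $W$. Also $P(B)=4\pi$.

Take two points of the curve and disjoint small neighborhoods $V_1,V_2$ of this form. Both colors occur near each point, so
$$2\gamma:=\min\{\Vol(B\cap V_1),\Vol(W\cap V_2)\}>0 .$$
The sets $E^-=W\cup X_\tau\cup V_1$ and $E^+=B\cup X_\tau\cup V_2$ are concave, and their intersection is connected. Join $\hN\setminus E^-$ to $E^+$ through
$$\hN\setminus E^-\ \subset\ B\setminus V_1\ \subset\ (B\setminus V_1)\cup V_2\ \subset\ B\cup V_2\ \subset\ E^+ .$$
In the second passage let $V_2$ grow continuously from a point, and in the third let $V_1$ shrink to a point. The two modifications have disjoint supports and neither increases the perimeter. One of them is always complete, so the perimeter stays at most $4\pi-2\gamma$. Given $\delta$, choose $\tau$ so that $\Vol(X_\tau)\leq\delta$ and the error in \eqref{gain} is at most $\gamma$. The first and last passages are then single steps of a $\delta$-chain of height $4\pi-\gamma$.
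\end{proof}

\begin{lemma}\label{family}
Let $\Si$ be an embedded extremal sphere that is not avoidable. Then every 2-plane sufficiently close to a tangent plane of $\Si$ is tangent to an extremal sphere close to $\Si$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} Let $J$ be the space of Jacobi fields of $\Si$. Equality holds in the proof of Lemma \ref{index}. So the components of any conformal diffeomorphism $y:\Si\to S^2$ with $\int y\varphi=0$ lie in $J$, and $J$ is the second eigenspace. By Cheng's nodal argument \cite{Ch}, a non-zero second eigenfunction on a sphere cannot vanish together with its gradient. Thus $\dim J=3$, the $y_i$ form a basis, and
\begin{equation}\label{jet}
J\to\mathbb R\oplus T_x^*\Si,\qquad\xi\mapsto(\xi(x),d\xi(x))
\end{equation}
is an isomorphism for each $x$.

For small $v\in C^{2,\alpha}(\Si)$, let $\mathbf A(v)$ be the area of the normal graph of $v$, and let $\mathbf H(v)$ be the gradient of $\mathbf A$ in $L^2(\Si)$. The function $\mathbf H(v)$ is the mean curvature of the graph times a positive factor. By the implicit function theorem, for small $z\in J$ there is a unique small $v(z)\in z+J^\perp$ with $\mathbf H(v(z))\in J$. Let $\Si_z$ be its graph, and put $a(z)=|\Si_z|$. Then $\nabla a(z)=\mathbf H(v(z))$, so
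\begin{equation}\label{smallH}
\|H_{\Si_z}\|_{C^1}\leq C|\nabla a(z)| .
\end{equation}

\textbf{Step 2.} We show that $a\geq4\pi$ near $0$. Fix a small $s_0>0$. For small $z$, the function $s\mapsto\mathbf A(v(z)+s\varphi)$ is concave on $[-s_0,s_0]$. It is critical at $s=0$, because $\varphi\in J^\perp$. So these nested graphs have area at most $a(z)$. If $z$ is small compared with $s_0$, the two extreme graphs have negative mean curvature in the direction pointing away from the slab between them. They bound concave sets $E^\pm$ that intersect in this slab, and we get $\delta$-seeds of height $a(z)$ for every $\delta$. If $a(z)<4\pi$ for arbitrarily small $z$, then $\Si$ would be avoidable.

\textbf{Step 3.} We derive a differential inequality for $a$. Let $q_z$ be the Hessian of $\mathbf A$ at $v(z)$. It is a symmetric form on $H^1(\Si)$, continuous in $z$, with $q_0(f,f)=Q_\Si(f)$. For $\xi\in J$ write $\widehat\xi=Dv(z)\xi\in\xi+J^\perp$. Differentiating $\mathbf H(v(z))=\nabla a(z)$ gives
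\begin{equation}\label{orth}
q_z(\widehat\xi,J^\perp)=0,\qquad q_z(\widehat\xi,\widehat\xi)=\nabla^2a(\xi,\xi).
\end{equation}
For small $z$ the form $q_z$ has index one on $J^\perp$, and $q_z(\varphi,\varphi)<0$.

Suppose that $q_z(f,\varphi)=0$, and let $\xi$ be the projection of $f$ to $J$. Then $f-\widehat\xi$ lies in $J^\perp$ and is $q_z$-orthogonal to $\varphi$. So $q_z$ is non-negative on it, and
\begin{equation}\label{lower}
\nabla^2a(\xi,\xi)\leq q_z(f,f).
\end{equation}

The variation $f$ moves $\Si_z$ with normal speed $\beta_zf$, where $\beta_z$ is a function $C^1$-close to $1$. The linearization of $\mathbf H$ differs from the Jacobi operator acting on this normal speed, with the appropriate density, only by terms containing $H$ or $\nabla H$. By \eqref{smallH},
\begin{equation}\label{compare}
q_z(f,f)\leq Q_{\Si_z}(\beta_zf)+C|\nabla a|\,\|f\|_{H^1}^2 .
\end{equation}

We have $q_z(f,\varphi)=\int_\Si fm_z$, where $m_z\to\lambda_1\varphi<0$ uniformly as $z\to0$. Hersch's argument gives a conformal diffeomorphism $y:\Si_z\to S^2$ such that the functions $f_i=y_i/\beta_z$ satisfy $q_z(f_i,\varphi)=0$. They are bounded in $H^1$. Let $\xi_i(z)$ be their projections to $J$. Summing \eqref{lower} and \eqref{compare} over $i$, and using \eqref{gauss} and Step 2, we get
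\begin{equation}\label{elliptic}
\sum_{i=1}^3\nabla^2a(\xi_i,\xi_i)\leq12\pi-3a+C|\nabla a|\leq C|\nabla a| .
\end{equation}

As $z\to0$, the conformal structures converge and the balancing measures converge to a smooth positive measure. So the M\"obius transformations used in balancing stay in a compact set. Along subsequences, the $f_i$ converge to the components of a conformal diffeomorphism $y:\Si\to S^2$ with $\int y\varphi=0$. These form a basis of $J$. Hence the left side of \eqref{elliptic} is a uniformly elliptic operator with bounded coefficients near $0$. Since $a$ has a local minimum at $0$, Hopf's strong maximum principle gives $a\equiv4\pi$ near $0$.

\textbf{Step 4.} By \eqref{smallH} the spheres $\Si_z$ are minimal, and by \eqref{orth} they have index one. So they are extremal. Send $(x,z)$ to the tangent plane of $\Si_z$ at the point over $x$. Since $Dv(0)\xi=\xi$, \eqref{jet} shows that this map to the five-dimensional bundle of 2-planes is a local diffeomorphism along $z=0$.
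\end{proof}

\subsection*{Completion of the proofs}

\begin{proof}[Proof of Theorem \ref{main}]
On the unit sphere a height function works. Suppose that $(M,g)$ is not the unit sphere. By perturbing and rescaling, choose bumpy metrics $g_j\to g$ with $\Scal_{g_j}\geq6$. For each piece of $g_j$, take the infimum of the numbers $a$ for which it is $a$-divisible. Let $N_j$ be a piece where this infimum takes its largest value $a_j$.

If $\liminf a_j<4\pi$, then Lemma \ref{glue}, applied for a suitable large $j$, gives a function for $g$ with both bounds strict. So assume that $\liminf a_j\geq4\pi$. We derive a contradiction.

Let $\Si_j\subset\Int N_j$ be the sphere from Proposition \ref{decomp}. Lemma \ref{seed} and Proposition \ref{grow} give $a_j\leq|\Si_j|\leq4\pi$. By \eqref{hersch}, $\int_{\Si_j}|A|^2\to0$. Small total curvature bounds the curvature pointwise \cite{CS}. So a subsequence of the immersions $\Si_j$ converges smoothly to an extremal sphere $\Si$ of $g$.

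Passing to a further subsequence, the unions of the chosen walls of $g_j$ converge in the Hausdorff sense to a closed set $\Gamma$, possibly empty. It is a union of stable immersed spheres, each a smooth limit of walls. We claim that $\Si\cap\Gamma=\emptyset$. Otherwise a sheet of $\Si$ meets a sheet of one of these spheres, and the two are limits of disjoint sheets. By the maximum principle and unique continuation, the two spheres then have the same image. But the image of $\Si$ has area at least $2\pi$, while a stable sphere has area at most $4\pi/3$.

Let $U$ be the component of $M\setminus\Gamma$ containing $\Si$. Every compact subset of $U$ lies in $\Int N_j$ for large $j$. Let $\mathcal S$ be the set of extremal spheres contained in $U$. Its members are totally geodesic and have the same area, and by the preceding argument their limits avoid $\Gamma$. So $\mathcal S$ is compact.

No member of $\mathcal S$ is avoidable. Otherwise take a neighborhood $\mathcal U$ of it with compact closure in $U$, the corresponding $\gamma$, and $\delta=\delta(\gamma/4)$ from Lemma \ref{morse} for $g$. Fix a $\delta/2$-seed of height $4\pi-\gamma$. It is determined by its restriction to $\mathcal U$ and the coloring, so it makes sense in $N_j$ for all large $j$. For such $j$ it is a $\delta$-seed of height $4\pi-\gamma/2$ with respect to $g_j$. Proposition \ref{grow} gives $a_j\leq4\pi-\gamma/4$, contrary to our assumption.

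By Lemma \ref{nonemb} all members of $\mathcal S$ are embedded. Their tangent planes form a non-empty compact subset of the connected bundle of 2-planes over $U$. By Lemma \ref{family} this subset is also open. So it is the whole bundle. In particular $U$ is compact, and $U=M$.

Thus every 2-plane is tangent to an embedded totally geodesic sphere, along which $\Scal=6$. The Codazzi equation gives $\Ric(\nu,e)=0$ whenever $e\perp\nu$. Hence $\Ric=2g$, and $M$ is a quotient of the unit sphere. Every great sphere projects to a member of $\mathcal S$, and so projects injectively. Any two points of $S^3$ lie on a great sphere, so $M$ is the unit sphere. This is the desired contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{waist}]
By Theorem \ref{main}, it remains to show that every continuous map from the unit sphere to a graph has a fiber of measure at least $4\pi$. Lift the map to a tree. There is a point $q$ such that the preimage $U_i$ of each branch at $q$ has at most half of the volume.

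Let $Z$ be the fiber over $q$. We may assume that $\mathcal H^2(Z)<\infty$. The $U_i$ are then disjoint sets of finite perimeter that cover almost all of $S^3$, and each point of $Z$ lies in at most two of their reduced boundaries. The isoperimetric inequality gives
$$2\mathcal H^2(Z)\geq\sum_iP(U_i)\geq\sum_i8\pi\,\frac{\Vol(U_i)}{\Vol(S^3)}=8\pi .\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cut}]
On the unit sphere take an equator. Otherwise take $f$ from Theorem \ref{main} with the strict area bound. A small perturbation makes its critical values distinct and preserves this bound. The graph of components of level sets then has valence at most three, and it is a tree because $b_1(M)=0$. Choose a point whose branches each carry at most half of the volume. One branch carries at least a third. A regular fiber on that branch, close to the chosen point, is the required surface.
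\end{proof}

\section{Further discussion}\label{discussion}

Our results concern closed manifolds. A first question is whether the constant $4\pi$ also holds for the complete non-compact manifolds treated in \cite{LW}. The construction in Lemma \ref{descent} is local, but our proof of Proposition \ref{decomp} uses compactness, and a non-compact piece need not contain a minimal sphere from which to start.

A second question is whether the genus can be bounded together with the sharp area. The minimizations in Lemmas \ref{morse} and \ref{descent} ignore topology. A genus bound would allow one to slice the fibers further into short 1-cycles, by the parametric method of \cite{LZ}.

Finally, we have no reason to think that the diameter bound $3\pi$ is optimal. Our argument also gives no area bound in dimensions $n\geq4$, where the slices have higher codimension and can no longer be treated as boundaries of nested sets.

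\end{document}
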